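\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ld}{ld}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Extension of complete isometries]{Extension of complete isometries
between arbitrary subspaces of noncommutative $L_p$-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Plotkin--Rudin--Hardin extension theorem for arbitrary von
Neumann algebras. For $p\in(0,\infty)\setminus2\N$, every complete isometry
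between subspaces of noncommutative $L_p$-spaces extends uniquely to a
canonical envelope, and the extension is induced by a $*$-isomorphism. De la
Salle had obtained this for unital maps on spaces of bounded operators in
finite von Neumann algebras. We need no boundedness, no unit and no trace.

The method also describes the ranges of all completely contractive
projections on noncommutative $L_p$-spaces, $1<p\neq2<\infty$.
\end{abstract}
\maketitle

\section*{Introduction}

When $p$ is not an even integer, a subspace of a classical $L_p$-space
remembers how it is embedded. Plotkin \cite{Plotkin} and Rudin \cite{Rudin}
proved that a unital isometry between such subspaces preserves joint
distributions. In the form given by Hardin \cite{Hardin} (see also
\cite{Lusky}) there is no unit: any isometry extends to a canonical larger
subspace, which is itself an $L_p$-space.

Isometries defined on a whole noncommutative $L_p$-space were described by
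Yeadon \cite{Yeadon} for semifinite algebras. Junge, Ruan and Sherman
\cite{JRS} described the $2$-isometries for arbitrary algebras, and Arhancet
\cite{Arh1} recently studied completely isometric copies of corners
$eL_p(\MM)f$. For subspaces with no algebraic structure, the best result
that we know of is the following one from \cite{dlS}. We write
$u_n=\id_{M_n}\otimes u$, and $VN(E)$ is the smallest unital von Neumann
subalgebra with which all elements of $E$ are affiliated.

\begin{thm}[de la Salle]\label{thm:dlS}
Let $p\in(0,\infty)\setminus 2\N$, and let $\MM$ and $\NN$ carry normal
faithful tracial states. Suppose that $E\subset L_p(\MM)$ is a subspace
consisting of bounded operators, and that a linear map $u:E\to L_p(\NN)$
satisfies
\begin{equation}\label{eq:affine}
\|1+X\|_p=\|1+u_n(X)\|_p\qquad(n\geq1,\ X\in M_n(E)).
\end{equation}
Then $u$ extends to a trace preserving $*$-isomorphism
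$VN(E)\to VN(u(E))$.
\end{thm}

Its proof recovers the $*$-moments of the elements of $E$. For unbounded
operators these moments need not exist, and when they exist they need not
determine the distribution. The unbounded case was therefore left open in
\cite{dlS}. So were the passage to non-unital maps, and the question of
whether matrices of one fixed size suffice in \eqref{eq:affine}. We settle
these three points.

\bigskip

We need some notation. Let $\MM$ and $\NN$ be arbitrary von Neumann
algebras. The \emph{core} $\widetilde\MM$ is the crossed product of $\MM$ by
a modular group. It carries the dual action $\theta$, whose fixed point
algebra is $\MM$, and a normal faithful semifinite trace $\nu$ with
$\nu\circ\theta_s=e^{-s}\nu$. Haagerup's space $L_p(\MM)$ consists of the
$\nu$-measurable operators $x$ such that $\theta_s(x)=e^{-s/p}x$ for all $s$
\cite{Haagerup,Terp}. If $\MM$ is semifinite, this is the usual $L_p$-space.

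We identify $M_n(L_p(\MM))$ with $L_p(M_n(\MM))$, and we keep the letters
$\nu,\theta$ for $\Tr\otimes\nu$ and $\id\otimes\theta$. A linear map $u$ is
a \emph{complete isometry} (resp.\ \emph{complete contraction}) if every
$u_n$ preserves (resp.\ does not increase) $\|\cdot\|_p$. For $p\geq1$ these
are the usual operator space notions \cite[Lemma 1.7]{Pisier}.

For a measurable operator $x$ put
\[
v(x)=x(1+x^*x)^{-1/2},\qquad
\hat x=e_{12}\otimes x=\begin{pmatrix}0&x\\0&0\end{pmatrix}.
\]
Given a subspace $E\subset L_p(\MM)$, let $\cA_E\subset M_2(\widetilde\MM)$
be the weak$^*$ closed $*$-algebra generated by the $v(\hat x)$, $x\in E$.
Let $\cR_E=\cA_E\cap M_2(\MM)$, and define the \emph{envelope} of $E$ by
\[
[E]=\{x\in L_p(\MM):v(\hat x)\in\cA_E\}.
\]
We shall see that $\cA_E$ is the core of $\cR_E$, and that $x\mapsto\hat x$
identifies $[E]$ with a corner $l_EL_p(\cR_E)r_E$. Here is our main result.

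\begin{thm}\label{thm:main}
Let $p\in(0,\infty)\setminus2\N$. Let $\MM,\NN$ be any von Neumann algebras,
$E\subset L_p(\MM)$ any subspace, and $u:E\to L_p(\NN)$ a complete isometry
with range $F$.
\begin{enumerate}
\item There is a unique $*$-isomorphism $\Pi:\cA_E\to\cA_F$ such that
$\Pi(v(\hat x))=v(\widehat{u(x)})$ for $x\in E$. It preserves $\nu$ and
commutes with $\theta$. In particular it maps $\cR_E$ onto $\cR_F$.
\item The map $u$ has a unique completely isometric extension
$\bar u:[E]\to L_p(\NN)$. Its range is $[F]$, and
$\widehat{\bar u(x)}=\Pi(\hat x)$ for $x\in[E]$.
\end{enumerate}
\end{thm}

We deduce that the boundedness assumption can be deleted from Theorem
\ref{thm:dlS}. This takes an extra argument, because $E$ is not assumed to
contain $1$ in \eqref{eq:affine}.

\begin{thm}\label{thm:tracial}
Let $p\in(0,\infty)\setminus2\N$, and let $\MM$ and $\NN$ carry normal
faithful tracial states. Let $E\subset L_p(\MM)$ be any subspace and
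$u:E\to L_p(\NN)$ a linear map satisfying \eqref{eq:affine}. Then there is a
unique trace preserving $*$-isomorphism $VN(E)\to VN(u(E))$ whose extension
to affiliated operators agrees with $u$ on $E$.
\end{thm}

The two remaining hypotheses are needed. For even $p$ the theorems already
fail for commutative algebras \cite{Rudin,dlS}, and Proposition
\ref{prop:size} shows that no fixed matrix size is enough.

The same computation gives a noncommutative form of Ando's theorem on
contractive projections.

\begin{thm}\label{thm:proj}
Let $1<p<\infty$, $p\neq2$, and let $\MM$ be any von Neumann algebra. A
subspace $E\subset L_p(\MM)$ is the range of a completely contractive
projection if and only if $E=[E]$. In particular, every such range is
completely isometric to a corner of a noncommutative $L_p$-space.
\end{thm}

Such a description was obtained by Ng and Ozawa \cite{NO} for $p=1$, and by
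Le Merdy, Ricard and Roydor \cite{LRR} for Schatten classes. Beyond Schatten
classes it was proved under additional assumptions on the projection:
$2$-positivity in \cite{AR}, and contractive decomposability in
\cite{Boffy}, with a converse in \cite{Arh1}. For even $p$, criteria for the
complete contractivity of a projection are also given in \cite{Arh2}.

\bigskip

The idea of the proof is to replace $X\in M_n(E)$ by the contraction
\[
R(X)=XX^*(1+XX^*)^{-1},
\]
computed in the core. Sufficiently long products of entries of $R(X)$ are
$\nu$-integrable. Because $\theta$ scales the trace, their traces can be
read off the Taylor coefficients of $b\mapsto\|(1+b)^{1/2}X\|_p^p$, up to a
factor which vanishes only for even $p$. This is a moment problem for
bounded operators, whatever $X$ is. We separate the different products with
the cyclic matrix units of \cite{dlS}. Viewing $L_p(\MM)$ inside a weak
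$L_p$-space of the core is a classical device \cite{FK}; see \cite{HJSZ} for
a recent use in an isometric problem.

Section \ref{sec:env} describes the envelope. Section \ref{sec:moments}
contains the two analytic results, one for each of Theorems \ref{thm:main}
and \ref{thm:tracial}. These theorems are proved in Section
\ref{sec:proof}, where we also discuss the size of the matrices. Section
\ref{sec:appl} proves Theorem \ref{thm:proj} and answers the closing
question of \cite{dlS} on the image of the unit.

\section{The envelope of a subspace}\label{sec:env}

Throughout, $0<p<\infty$ and $q=p/2$, and \emph{we fix an integer $m>q$}.
We write $\cL_0$ for the $*$-algebra of $\nu$-measurable operators, and
$\cL_r$ for the tracial $L_r$-space of $\nu$. For $x\in L_p(\MM)$ and $t>0$
one has \cite[Lemma 4.8]{FK}
\begin{equation}\label{eq:weak}
\nu\big(\chi_{(t,\infty)}(|x|)\big)=t^{-p}\|x\|_p^p,\qquad
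\mu_t(x)=t^{-1/p}\|x\|_p,
\end{equation}
where $\mu_t$ is the generalized singular number. Consequently
\begin{equation}\label{eq:mellin}
\nu(f(x^*x))=q\|x\|_p^p\int_0^\infty f(t)t^{-q-1}\,dt
\end{equation}
whenever $f(0)=0$ and the integral converges absolutely. In particular
$v(x)\in\cL_{2m}$ and $R(x)=v(x)v(x)^*\in\cL_m$.

By a \emph{subalgebra} of a core we mean a weak$^*$ closed $*$-subalgebra
$\cA$, whose unit $e$ may differ from $1$. Let $\cL_0(\cA)$ be the set of
$x\in\cL_0$ with $v(x)\in\cA$. Equivalently, $x=exe$ and $x$ is affiliated
with $\cA+\C1$. This is a $*$-algebra, stable under polar decomposition, and
$M_n(\cL_0(\cA))=\cL_0(M_n(\cA))$.

For $S\subset L_p(\MM)$, let $W^*(S)$ be the subalgebra generated by $v(S)$.
It is $\theta$-invariant. Its unit is the supremum of the finite trace
projections $\chi_{(t,\infty)}(|x|)$, $x\in S\cup S^*$, $t>0$, so $\nu$ is
semifinite on it. A trace preserving $*$-isomorphism between two such
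algebras extends to their measurable operators, and we use the same letter
for the extension.

The following lemma is a routine consequence of duality for crossed
products.

\begin{lemma}\label{lem:core}
Let $S\subset L_p(\MM)$, $\cA=W^*(S)$ and $\cR=\cA\cap\MM$. Then
$(\cA,\theta,\nu)$ is a core of $\cR$. Hence
$L_p(\cR)=L_p(\MM)\cap\cL_0(\cA)$, completely isometrically.
\end{lemma}

\begin{proof}
The unit $e$ of $\cA$ is $\theta$-fixed. Replacing $\MM$ by $e\MM e$, we
assume $e=1$. Choose a maximal family $(h_i)$ of nonzero positive elements
of $L_1(\MM)\cap\cL_0(\cA)$ with orthogonal supports $s_i$. These supports
lie in $\cR$. If $f=1-\sum s_i$ were nonzero, then $xf\neq0$ for some
$x\in S\cup S^*$, and $|xf|^p$ could be added to the family. So
$\sum s_i=1$.

Thus $h=\sum h_i$ is the density of a normal faithful semifinite weight
$\varphi$ on $\MM$. This means that the dual weight
$\varphi\circ\int\theta_s\,ds$ equals $\nu(h\,\cdot)$. The modular group
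$\sigma^\varphi_t=\mathrm{Ad}\,h^{it}$ preserves $\cR$, since
$h^{it}\in\cA$. The weight $\varphi|_\cR$ is semifinite, since
$\varphi(s_i)<\infty$. Its modular group is therefore
$\sigma^\varphi|_\cR$.

The unitary group $h^{it}\in\cA$ satisfies
$\theta_s(h^{it})=e^{-ist}h^{it}$. Under this condition Landstad's theorem
\cite{Landstad} states that $\cA$ is the crossed product of
$\cA^\theta=\cR$ by $\mathrm{Ad}\,h^{it}$, with canonical unitaries $h^{it}$
and dual action $\theta$. Finally, the dual weight of $\varphi|_\cR$ is the
restriction of $\nu(h\,\cdot)$, so the canonical trace is $\nu|_\cA$.
\end{proof}

Apply this to $\cA_E=W^*(\hat E)$. Writing $s(\cdot)$ for supports, the
projections
\[
l_E=e_{11}\otimes\bigvee_{x\in E}s(xx^*),\qquad
r_E=e_{22}\otimes\bigvee_{x\in E}s(x^*x)
\]
belong to $\cR_E$, and their sum is its unit. Therefore
\begin{equation}\label{eq:corner}
\{\hat x:x\in[E]\}=l_EL_p(\cR_E)r_E.
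\end{equation}
Note also that $E\subset[E]$, that $\cA_{[E]}=\cA_E$, and that $[E]=E$ if
$E$ is a corner $eL_p(\MM)f$.

Let $\Gamma_E$ be the set of all entries of the matrices $R(X)$, for
$n\geq1$ and $X\in M_n(E)$. It is a self-adjoint subset of
$\cL_m\cap\cL_\infty$. Let $\cB_E\subset\widetilde\MM$ be the subalgebra
that it generates.

\begin{lemma}\label{lem:corner}
We have $l_E\cA_El_E\subset e_{11}\otimes\cB_E$, and $l_E$ has full central
support in $\cA_E$.
\end{lemma}

\begin{proof}
The algebra $l_E\cA_El_E$ is generated by the $e_{11}\otimes v(x)v(y)^*$
with $x,y\in E$. Take $X=e_{11}\otimes x+e_{21}\otimes y$. As $XX^*$ is a
function of $R(X)$ vanishing at $0$, its entries $xx^*$, $xy^*$, $yy^*$ lie
in $\cL_0(\cB_E)$. Hence so does the bounded operator
\[
v(x)v(y)^*=(1+xx^*)^{-1/2}\,xy^*\,(1+yy^*)^{-1/2}.
\]
A central projection orthogonal to $l_E$ annihilates every generator
$v(\hat x)=l_Ev(\hat x)$, so it is zero.
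\end{proof}

We call \emph{long word} a product of at least $m$ elements of $\Gamma_E$.
Long words lie in $\cL_1\cap\cL_\infty$. For a finite self-adjoint set
$J\subset\Gamma_E$, put
\begin{equation}\label{eq:wJ}
w_J=\Big(\sum_{g\in J}g^*g\Big)^m.
\end{equation}
The supports of the $w_J$ increase to the unit of $\cB_E$. If $b$ is in the
$*$-algebra generated by $\Gamma_E$, which is weak$^*$ dense in $\cB_E$,
then $w_Jbw_J$ is a linear combination of long words.

\section{Recovering moments from the $p$-norms}\label{sec:moments}

Define numbers $c_0,\dots,c_m$ and a function $\ell$ on $[0,\infty)$ by
\[
Q(z)=\prod_{i=1}^m(z-2^i)=\sum_{j=0}^mc_jz^j,\qquad
\ell(t)=\sum_{j=0}^mc_j\log(1+2^jt).
\]
For $i\geq1$, the coefficient of $t^i$ in the Taylor series of $\ell$ is
$(-1)^{i-1}Q(2^i)/i$. So $\ell(t)$ and $t\ell'(t)$ are $O(t^{m+1})$ at $0$.
At infinity $\ell(t)=O(\log t)$ and $t\ell'(t)=O(1)$. The hypothesis on $p$
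will be used only through
\begin{equation}\label{eq:Q}
Q(2^q)\neq0\quad\text{if }p\notin2\N.
\end{equation}

\subsection{Linear case}
Fix $X\in M_n(L_p(\MM))$ and a self-adjoint contraction $b\in M_n$. For
$-1<\eps<1$ and $s>0$ put
\begin{gather*}
A_\eps=X^*(1+\eps b)X,\qquad D_s=(1+sX^*X)^{-1},\\
K_s=\sqrt s\,XD_s,\qquad R_s=R(\sqrt s\,X).
\end{gather*}

\begin{lemma}\label{lem:series}
We have
\begin{align}
(1+sA_\eps)^{-1}&=D_s+\sum_{k\geq1}(-\eps)^kK_s^*b(R_sb)^{k-1}K_s,
\label{eq:series1}\\
\sqrt s\,(1+sA_\eps)^{-1}X^*&=\sum_{k\geq0}(-\eps)^kK_s^*(bR_s)^k.
\label{eq:series2}
\end{align}
In both series the coefficients are contractions, and those of index
$k\geq m$ form a bounded sequence in $\cL_1$.
\end{lemma}

\begin{proof}
Let $V=v(\sqrt sX)$, so that $VV^*=R_s$ and $VD_s^{1/2}=K_s$. In $\cL_0$ we
have $1+sA_\eps=D_s^{-1/2}(1+\eps V^*bV)D_s^{-1/2}$. Inverting the middle
factor by its Neumann series gives both formulas. For $k\geq m$, H\"older's
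inequality gives $\|(V^*bV)^k\|_{\cL_1}\leq\|V\|_{\cL_{2m}}^{2m}$.
\end{proof}

The first $m$ coefficients need not be integrable. We deal with them by the
following observation.

\smallskip
$(*)$ \emph{If a finite linear combination of these series, for various
values of $s$, has its sum in $\cL_1$ for every $\eps\in(-1,1)$, then all
its coefficients are in $\cL_1$, and it converges in
$\cL_1\cap\cL_\infty$.}

\smallskip\noindent
Indeed the tail converges in $\cL_1\cap\cL_\infty$. The terms of index $k<m$
then form a polynomial in $\eps$ with values in $\cL_1$, and Lagrange
interpolation applies.

\begin{prop}\label{prop:taylor}
Let $C=q\int_0^\infty\ell'(t)t^{-q}\,dt$. The function
$\eps\mapsto C\|(1+\eps b)^{1/2}X\|_p^p$ is the sum of a power series on
$(-1,1)$. For $k\geq m$, the coefficient of $\eps^k$ is
\[
(-1)^{k-1}\,\frac qk\,Q(2^q)\,\nu\big((bR(X))^k\big).
\]
\end{prop}

\begin{proof}
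Let $f(t)=t\ell'(t)=\sum_jc_j\big(1-(1+2^jt)^{-1}\big)$. By
\eqref{eq:mellin}, $f(A_\eps)$ is in $\cL_1$ and its trace is the function
in the statement. By \eqref{eq:series1} and $(*)$, this trace is a power
series. For $k\geq m$ its $k$-th coefficient is
$(-1)^{k-1}\sum_jc_j\psi(2^j)$, where
\[
\psi(s)=\nu\big(K_sK_s^*\,b(R_sb)^{k-1}\big).
\]
The formula $R_s=R_1\cdot s(1+(s-1)R_1)^{-1}$ shows that $s\mapsto R_s$ is
differentiable in $\cL_k$, with $s\frac{d}{ds}R_s=R_s(1-R_s)=K_sK_s^*$. So
the function $\phi(s)=\nu((R_sb)^k)$ satisfies $s\phi'(s)=k\psi(s)$.

Choose $t$ with $e^{-t}=s^q$. Then $\theta_t(X)=\sqrt sX$, so
$\theta_t(R_1)=R_s$, while $\theta_t(b)=b$. Since $\theta_t$ scales the
trace, $\phi(s)=s^q\phi(1)$. Hence $\psi(s)=\frac qks^q\phi(1)$ and
$\sum_jc_j\psi(2^j)=\frac qkQ(2^q)\phi(1)$.
\end{proof}

\begin{cor}\label{cor:words}
Let $p\notin2\N$, and let $u:E\to L_p(\NN)$ be a complete isometry. Let
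$k\geq m$. For $1\leq j\leq k$, let $g_j$ be an entry of $R(X_j)$, where
$X_j\in M_{n_j}(E)$, and let $g_j'$ be the same entry of
$R(u_{n_j}(X_j))$. Then
\[
\nu(g_1\cdots g_k)=\nu(g'_1\cdots g'_k).
\]
\end{cor}

\begin{proof}
By Proposition \ref{prop:taylor} and \eqref{eq:Q}, the number
$\nu((bR(X))^k)$ does not change when $X\in M_n(E)$ is replaced by $u_n(X)$.
This holds for self-adjoint contractions $b$. It then holds for all
$b\in M_n$, because it is a polynomial identity in the entries of $b$.

Given $b_1,\dots,b_k\in M_n$, apply this to $1_k\otimes X$ and
$b=\sum_je_{j,j+1}\otimes b_j$, with indices modulo $k$. The trace in
question equals $k\,\nu(b_1R(X)\cdots b_kR(X))$. It remains to take
$X=X_1\oplus\dots\oplus X_k$ and to let the $b_j$ be suitable matrix units.
\end{proof}

\subsection{Affine case}
This subsection is needed only for Theorem \ref{thm:tracial}. Here $\MM$ and
$\NN$ carry normal faithful tracial states, both denoted by $\tau$, and
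$L_p$ is the tracial $L_p$-space. On matrices we also write $\tau$ for
$\Tr\otimes\tau$.

By \cite[Section 2]{HS}, the affiliated operators $z$ with
$\tau(\log^+|z|)<\infty$ form a $*$-algebra containing $L_p$. On this
algebra the logarithm of the Fuglede--Kadison determinant,
$\ld z=\tau(\log|z|)$, satisfies $\ld(zz')=\ld z+\ld z'$. A unipotent
triangular $2\times2$ matrix is unitarily conjugate to its inverse, so $\ld$
vanishes on it. Gaussian elimination then gives, for a scalar $\kappa>0$,
\begin{equation}\label{eq:schur}
\ld\begin{pmatrix}z&w^*\\w&\kappa1\end{pmatrix}
=\ld(z-\kappa^{-1}w^*w)+\ld(\kappa1).
\end{equation}

For $x\in L_p(\MM)$, $s\geq0$ and $t>0$, put
\[
H(s,t)=|1+sx|^2+t|x|^2=\frac t{s^2+t}+(s^2+t)\Big|x+\frac s{s^2+t}\Big|^2.
\]
This operator has a bounded inverse. We set
\[
\Lambda_x(s,t)=\ld H(s,t),\qquad B(s,t)=t\,xH(s,t)^{-1}x^*,\qquad
\beta_x(s,t)=\tau\big(B(s,t)^m\big).
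\]

\begin{lemma}\label{lem:beta}
The following properties hold.
\begin{enumerate}
\item $\partial_t^m\Lambda_x=(-1)^{m-1}(m-1)!\,t^{-m}\beta_x$.
\item The function $\eps\mapsto\beta_x(s,(1+\eps)t)$ extends holomorphically
to $|\eps|<1/2$, where its modulus is at most $3^m\beta_x(s,t)$.
\item There is a nondecreasing function $\omega$ with
$\int_0^\infty\omega(r)r^{-q-1}dr<\infty$ such that
$0\leq\beta_x(s,t)\leq\omega(s^2+t)$.
\item $\beta_x$ is continuous on $[0,\infty)\times(0,\infty)$.
\item For each $s$, $\Lambda_x(s,t)-\Lambda_x(0,t)\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=H(s,t)$ and $B=B(s,t)$. The operator $V=\sqrt t\,xH^{-1/2}$ is a
contraction with $VV^*=B$, and
$H(s,(1+\eps)t)=H^{1/2}(1+\eps V^*V)H^{1/2}$. Hence
\[
\Lambda_x(s,(1+\eps)t)=\Lambda_x(s,t)+\tau(\log(1+\eps B))\qquad(|\eps|<1).
\]
Differentiating $m$ times at $\eps=0$ gives (1). Differentiating at a
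general $\eps$ then gives
$\beta_x(s,(1+\eps)t)=(1+\eps)^m\tau(B^m(1+\eps B)^{-m})$, whence (2).

We have $B\leq1$, and $B\leq(s^2+t)xx^*$ because $H\geq t/(s^2+t)$. Singular
numbers are monotone, so (3) holds with
$\omega(r)=\tau(\min(1,r\,xx^*)^m)$. The integral equals
$(\frac1{m-q}+\frac1q)\|x\|_p^p$.

Next, $H$ dominates a positive multiple of $1+x^*x$, and
$\pm(x+x^*)\leq1+x^*x$. As $(s',t')\to(s,t)$ we therefore have
$(1-o(1))H\leq H(s',t')\leq(1+o(1))H$. So $B(s',t')\to B$ in norm, which
gives (4). Finally, (5) follows from
\[
\pm\big(H(s,t)-H(0,t)\big)\leq\Big(\frac s{\sqrt t}+\frac{s^2}t\Big)H(0,t).
\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Lambda}
Let $p\notin2\N$, $x\in L_p(\MM)$ and $y\in L_p(\NN)$. If
$\|1+a\otimes x\|_p=\|1+a\otimes y\|_p$ for every $a\in M_2$, then
$\Lambda_x=\Lambda_y$.
\end{lemma}

\begin{proof}
For $\alpha,\gamma>0$, and with $\rho=1/(1+\lambda)$, define
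\begin{align*}
I_x(\alpha,\gamma)
&=\int_0^\infty\beta_x\big(\alpha\rho,\gamma\rho(1-\rho)\big)
\lambda^{q-1}\,d\lambda\\
&=\int_0^1\beta_x\big(\alpha\rho,\gamma\rho(1-\rho)\big)
\rho^{-q-1}(1-\rho)^{q-1}\,d\rho.
\end{align*}
Lemma \ref{lem:beta}(3) gives
\begin{equation}\label{eq:dom}
\beta_x\big(\alpha\rho,\gamma\rho(1-\rho)\big)
\leq\omega\big(\max(\alpha^2,\gamma)/\lambda\big).
\end{equation}
So $I_x(\alpha,\gamma)$ is at most a constant times
$\max(\alpha^2,\gamma)^q$. We show that the $p$-norms determine $I_x$, then
$\beta_x$, then $\Lambda_x$.

\emph{Step 1.} For $\gamma>\alpha^2$ consider
\[
T=\begin{pmatrix}1+\alpha x&0\\ \sqrt{\gamma-\alpha^2}\,x&1\end{pmatrix},
\qquad L(\lambda,\gamma)=\ld(1+T^*T/\lambda).
\]
The lower right entry of $\lambda+T^*T$ is $1+\lambda$, and its Schur
complement is
\[
\lambda+|1+\alpha x|^2+(\gamma-\alpha^2)(1-\rho)|x|^2
=(1+\lambda)\,H\big(\alpha\rho,\gamma\rho(1-\rho)\big).
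\]
By \eqref{eq:schur},
$L(\lambda,\gamma)=2\log(1+1/\lambda)+\Lambda_x(\alpha\rho,\gamma\rho(1-\rho))$.
Therefore
\begin{equation}\label{eq:dL}
\partial_\gamma^mL(\lambda,\gamma)
=(-1)^{m-1}(m-1)!\,\gamma^{-m}\beta_x\big(\alpha\rho,\gamma\rho(1-\rho)\big).
\end{equation}
On the other hand, $\int_0^\infty|\ell(t)|t^{-q-1}dt<\infty$. Fubini's
theorem, applied to $\tau(\ell(T^*T/\lambda))$, gives
\[
\|T\|_p^p\int_0^\infty\ell(t)t^{-q-1}\,dt
=\int_0^\infty\Big(\sum_jc_jL(2^{-j}\lambda,\gamma)\Big)\lambda^{q-1}\,d\lambda.
\]
Take the $m$-th forward difference quotient of this identity in $\gamma$,
with step $\delta\leq1$. By the mean value theorem, \eqref{eq:dL} and
\eqref{eq:dom}, the difference quotient of $L(\lambda,\cdot)$ is bounded by
$(m-1)!\,\gamma^{-m}\omega((\gamma+m)/\lambda)$. This bound is integrable
against $\lambda^{q-1}d\lambda$. We may thus separate the terms of the sum,
rescale $\lambda$ in each, and let $\delta\to0$. The right-hand side tends to
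\[
(-1)^{m-1}(m-1)!\,\gamma^{-m}\,Q(2^q)\,I_x(\alpha,\gamma).
\]
The left-hand side is the same for $x$ and $y$. By \eqref{eq:Q},
$I_x(\alpha,\gamma)=I_y(\alpha,\gamma)$ for $\gamma>\alpha^2$. By Lemma
\ref{lem:beta}(2), both sides are real analytic in $\gamma\in(0,\infty)$.
Hence $I_x=I_y$.

\emph{Step 2.} For $\xi,\eta>0$, the substitution $s=r\rho/\xi$,
$\sigma=r(1-\rho)/\eta$ gives
\begin{multline*}
\int_0^\infty\!\!\int_0^\infty\beta_x(s,s\sigma)\,s^{-q-1}\sigma^{q-1}
e^{-\xi s-\eta\sigma}\,ds\,d\sigma\\
=\Big(\frac\xi\eta\Big)^q\int_0^\infty
I_x\Big(\frac r\xi,\frac{r^2}{\xi\eta}\Big)e^{-r}\,\frac{dr}r.
\end{multline*}
This is finite, because the value of $I_x$ that appears is $O(r^{2q})$. The
Laplace transform is injective, so $\beta_x=\beta_y$ almost everywhere. By
Lemma \ref{lem:beta}(4), equality holds on all of
$[0,\infty)\times(0,\infty)$.

\emph{Step 3.} By Lemma \ref{lem:beta}(1),
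$\Lambda_x(s,\cdot)-\Lambda_y(s,\cdot)$ is a polynomial for each $s\geq0$.
The function $\Lambda_x(0,t)=\tau(\log(1+t|x|^2))$ is $O(\log t)$ at
infinity and tends to $0$ at $0$, and likewise for $y$. So the polynomial is
zero for $s=0$. For $s>0$ it then tends to $0$ at infinity by Lemma
\ref{lem:beta}(5), and is again zero.
\end{proof}

\begin{prop}\label{prop:unit}
Let $p\notin2\N$. If $u:E\to L_p(\NN)$ satisfies \eqref{eq:affine}, then
$z1+x\mapsto z1+u(x)$ is a well defined complete isometry on $\C1+E$.
\end{prop}

\begin{proof}
Fix $a\in M_n$, $X\in M_n(E)$ and $\lambda>0$. Put
$d=(\lambda+a^*a)^{-1/2}$, $b_1=da^*$ and $W=Xd$. Then $\|b_1\|<1$ and
\[
d\,(\lambda+|a\otimes1+X|^2)\,d=1+b_1W+W^*b_1^*+W^*W.
\]
Choose $t>0$ small and $b_2\in M_n$ with $(1+t)b_1^*b_1+t\,b_2^*b_2=1$. Let
\[
Z=\begin{pmatrix}b_1W&0\\b_2W&0\end{pmatrix}\in M_{2n}(E).
\]
The lower right block of $|1+Z|^2+t|Z|^2$ is $1$. Its Schur complement is
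\[
|1+b_1W|^2+t|b_1W|^2+t|b_2W|^2=1+b_1W+W^*b_1^*+W^*W.
\]
Consequently
\[
\ld(\lambda+|a\otimes1+X|^2)=\ld(\lambda+a^*a)+\ld(|1+Z|^2+t|Z|^2).
\]
Lemma \ref{lem:Lambda} applies to $Z$ and $u_{2n}(Z)$, once the traces are
normalized. So the left-hand side does not change when $X$ is replaced by
$u_n(X)$. Its derivative in $\lambda$ is the Stieltjes transform of the
distribution of $|a\otimes1+X|^2$. Hence
$\|a\otimes1+X\|_p=\|a\otimes1+u_n(X)\|_p$. The case $n=1$ shows that the
map is well defined.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:tracial}}
\label{sec:proof}

In this section $p\notin2\N$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider the graph $G=\{x\oplus u(x):x\in E\}\subset L_p(\MM\oplus\NN)$. The
core of $\MM\oplus\NN$ is $\widetilde\MM\oplus\widetilde\NN$. It carries two
normal traces, $\nu_1(y\oplus y')=\nu(y)$ and $\nu_2(y\oplus y')=\nu(y')$.
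We claim that they coincide on $\cA_G$.

Corollary \ref{cor:words} says that $\nu_1$ and $\nu_2$ agree on long words
in $\Gamma_G$. Take $w_J$ as in \eqref{eq:wJ}. The two normal functionals
$b\mapsto\nu_i(w_Jbw_J)$ agree on a weak$^*$ dense subalgebra of $\cB_G$,
hence on $\cB_G$. For $\delta>0$, the projection
$e=\chi_{(\delta,\infty)}(w_J)$ can be written $e=w_Jd=dw_J$ with
$d\in\cB_G$. So for $0\leq b\in\cB_G$ the number
\[
\nu_i(b^{1/2}eb^{1/2})=\nu_i(ebe)=\nu_i(w_J\,dbd\,w_J)
\]
does not depend on $i$. Let $\delta$ decrease to $0$, and then let $J$
increase. Normality gives $\nu_1(b)=\nu_2(b)$.

By Lemma \ref{lem:corner}, the two traces agree on $l_G\cA_Gl_G$. Since
$l_G$ has full central support, there are partial isometries $y_\iota$ in
$\cA_G$ such that $y_\iota^*y_\iota\leq l_G$ and $\sum y_\iota y_\iota^*$ is
the unit of $\cA_G$. For $0\leq a\in\cA_G$ we have
$\nu_i(a)=\sum_\iota\nu_i(y_\iota^*ay_\iota)$. This proves the claim.

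The coordinate maps $\pi_1:\cA_G\to\cA_E$ and $\pi_2:\cA_G\to\cA_F$ are
normal $*$-homomorphisms commuting with $\theta$. They are onto, since their
ranges are weak$^*$ closed and contain the generators. If $\pi_1(a)=0$, then
$\nu_2(a^*a)=\nu_1(a^*a)=0$, so $a=0$. Thus $\pi_1$ is injective, and so is
$\pi_2$. The isomorphism $\Pi=\pi_2\pi_1^{-1}$ has all the properties in
(1). It is unique because it is prescribed on generators.

The extension of $\Pi$ to measurable operators sends $\hat x$ to
$\widehat{u(x)}$ for $x\in E$. Hence $\Pi(l_E)=l_F$ and $\Pi(r_E)=r_F$. As
$\Pi$ commutes with $\theta$, it maps $L_p(\cR_E)$ onto $L_p(\cR_F)$. By
\eqref{eq:corner}, the formula in (2) defines a linear bijection
$\bar u:[E]\to[F]$ extending $u$. It is completely isometric by
\eqref{eq:weak}, because $\id_{M_n}\otimes\Pi$ preserves $\nu$.

Let $u':[E]\to L_p(\NN)$ be another completely isometric extension. By (1),
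it is implemented by a normal $*$-homomorphism $\Pi'$ defined on
$\cA_{[E]}=\cA_E$. Since $\Pi'=\Pi$ on the generators of $\cA_E$, we get
$\Pi'=\Pi$ and $u'=\bar u$.
\end{proof}

The theorem gives an intrinsic description of the envelope.

\begin{cor}
The envelope $[E]$ is the smallest subspace of $L_p(\MM)$ that contains $E$
and is completely isometric to a corner of a noncommutative $L_p$-space.
\end{cor}

\begin{proof}
It is such a subspace by \eqref{eq:corner}. If $E'\supset E$ is the
completely isometric image of a corner, then $[E']=E'$ by Theorem
\ref{thm:main}(2). So $[E]\subset E'$.
\end{proof}

\subsection{Unital maps}
The $2\times2$ matrices disappear as soon as $u$ sends one nonsingular
positive element to a positive element.

\begin{cor}\label{cor:state}
In Theorem \ref{thm:main}, suppose that $E$ contains a positive element $h$
with support $1$, and that $u(h)\geq0$. Then there is a trace preserving
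$*$-isomorphism $\pi:W^*(E)\to W^*(F)$ with $\pi(x)=u(x)$ for all $x\in E$.
The unit of $W^*(F)$ is the support $f$ of $u(h)$.
\end{cor}

\begin{proof}
Comparing the polar decompositions of $\hat h$ and $\widehat{u(h)}$ gives
$\Pi(e_{12}\otimes1)=e_{12}\otimes f$. Hence
$\Pi(e_{ij}\otimes1)=e_{ij}\otimes f$ for all $i,j$, and the unit of $\cA_F$
is $1_2\otimes f$. Since they contain these matrix units,
$\cA_E=M_2(W^*(E))$ and $\cA_F=M_2(W^*(F))$, and $\Pi$ has the form
$\id\otimes\pi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tracial}]
By Proposition \ref{prop:unit}, we may assume that $1\in E$, that $u(1)=1$,
and that $u$ is a complete isometry. The core of $\MM$ is
$\MM\bar\otimes L_\infty(\R)$, with $\nu=\tau\otimes e^{-t}dt$. The tracial
$L_p$-space is identified with Haagerup's by $x\mapsto xh$, where $h$ is the
central operator $1\otimes e^{t/p}$ \cite{Terp}. Put
$e=\chi_{(1,\infty)}(h)$, and let $h',e'$ be the corresponding operators for
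$\NN$.

Corollary \ref{cor:state} gives a trace preserving $*$-isomorphism $\pi$
with $\pi(xh)=u(x)h'$ for $x\in E$. In particular $\pi(h)=h'$. Multiplying
$xh$ by $h^{-1}e$, which is a bounded function of $h$, we get
$\pi(xe)=u(x)e'$. Hence $\pi(v(x)e)=v(u(x))e'$, and $\pi$ maps $VN(E)e$ onto
$VN(u(E))e'$.

The map $y\mapsto ye$ is a normal injective $*$-homomorphism on $\MM$ with
$\nu(ye)=\tau(y)$, and the same holds for $\NN$. We obtain a trace
preserving $*$-isomorphism $VN(E)\to VN(u(E))$ sending $v(x)$ to $v(u(x))$
for $x\in E$. This last condition determines it, and is equivalent to saying
that its extension sends $x$ to $u(x)$.
\end{proof}

\subsection{No fixed matrix size is enough}
Fix $n$, and an odd integer $r>2n^2$. For $d=2^{(r-1)/2}$ there are
anticommuting self-adjoint unitaries $\gamma_1,\dots,\gamma_r\in M_d$ whose
product is a scalar. Let $E$ be the span of $1,\gamma_1,\dots,\gamma_r$, and
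define $u(1)=1$ and $u(\gamma_i)=-\gamma_i$. Up to a change of generators
and an inner automorphism, this is the map studied in
\cite[Section 7]{LRR}, and the second assertion below goes back to that
paper.

\begin{prop}\label{prop:size}
For every $X\in M_n(E)$, the matrices $X$ and $u_n(X)$ are unitarily
conjugate. However, $u$ is not a complete isometry for any $p\notin2\N$.
\end{prop}

\begin{proof}
Write $X=a_0\otimes1+\sum_{i\geq1}a_i\otimes\gamma_i$. Since
$r>\dim_\R M_n$, there is a unit vector $\xi\in\R^r$ with
$\sum\xi_ia_i=0$. Then $w=\sum\xi_i\gamma_i$ is a self-adjoint unitary with
$w\gamma_iw=2\xi_iw-\gamma_i$. So $(1\otimes w)X(1\otimes w)=u_n(X)$.

If $u$ were a complete isometry, it would extend to a unital homomorphism by
Theorem \ref{thm:tracial}. This homomorphism would send the nonzero scalar
$\gamma_1\cdots\gamma_r$ to its opposite.
\end{proof}

In the notation of \cite{dlS}, this says that $n_{p,1}=n_p=N=\infty$ for all
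$p\notin2\N$.

\section{Further applications}\label{sec:appl}

\subsection{Completely contractive projections}
Let $1<p<\infty$, with conjugate exponent $p'$. By \eqref{eq:weak},
$L_p(\MM)\subset\cL_1+\cL_\infty$, and
\begin{equation}\label{eq:kyfan}
\int_0^s\mu_t(x)\,dt=p's^{1/p'}\|x\|_p\qquad(x\in L_p(\MM),\ s>0).
\end{equation}
The space $L_p(\MM)$ is smooth \cite{PX}. We use this as in \cite{CS}: if a
functional $\phi$ attains its norm at a nonzero vector fixed by a
contraction $P$, then $\phi\circ P=\phi$.

\begin{lemma}\label{lem:orth}
Let $1<p<\infty$, $p\notin2\N$. Let $P$ be a completely contractive
projection of $L_p(\MM)$ onto $E$, and let $z\in\ker P$. Then
\[
\nu\big(w\,z\,(1+x^*x)^{-1}x^*\big)=0
\]
for every $x\in E$ and every long word $w$ in $\Gamma_E$.
\end{lemma}

\begin{proof}
Let $X=U|X|$ be a nonzero element of $M_n(E)$, and let $Z\in M_n\otimes z$.
For $\lambda>0$ consider the functional
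$\phi(W)=\nu(\chi_{(\lambda,\infty)}(|X|)U^*W)$ on $L_p(M_n(\MM))$. If $s$
is the trace of this spectral projection, then
$|\phi(W)|\leq\int_0^s\mu_t(W)\,dt$, with equality for $W=X$. By
\eqref{eq:kyfan}, $\phi$ attains its norm at $X$. Hence
$\phi(Z)=\phi(P_nZ)=0$.

The function $\psi(t)=t\ell'(t^2)$ is continuous, is $O(t^{2m+1})$ at $0$,
and vanishes at infinity. By \eqref{eq:weak}, $\psi(|X|)$ is a limit in
$\cL_1\cap\cL_\infty$ of linear combinations of the projections
$\chi_{(\lambda,\infty)}(|X|)$. So $\ell'(X^*X)X^*=\psi(|X|)U^*$ belongs to
$\cL_1\cap\cL_\infty$, and $\nu(\ell'(X^*X)X^*Z)=0$.

We now use the notation of Lemma \ref{lem:series}. Replace $X$ by
$(1+\eps b)^{1/2}X$ and $Z$ by $(1+\eps b)^{-1/2}Z$. We find that
$\ell'(A_\eps)X^*\in\cL_1$ and $\nu(\ell'(A_\eps)X^*Z)=0$. Since
$\ell'(t)=\sum_jc_j2^j(1+2^jt)^{-1}$, formula \eqref{eq:series2} and $(*)$
give, for $k\geq m$,
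\[
0=\sum_jc_j\,\nu\big(K_{2^j}^*(bR_{2^j})^k\,2^{j/2}Z\big)
=Q(2^q)\,\nu\big(K_1^*(bR_1)^kZ\big).
\]
For the second equality we used that
$K_s^*(bR_s)^k\sqrt sZ=\theta_t(K_1^*(bR_1)^kZ)$ when $e^{-t}=s^q$. By
\eqref{eq:Q} the last trace vanishes. Being a polynomial in $b$, it vanishes
for all $b\in M_n$.

Apply this to $1_{k+1}\otimes X$, to $b=\sum_{j=1}^ke_{j,j+1}\otimes b_j$
and to $e_{k+1,1}\otimes Z$. We get
$\nu(K_1^*\,b_1R_1\cdots b_kR_1\,Z)=0$ for all $b_1,\dots,b_k\in M_n$. Now
take $X=x\oplus X_1\oplus\dots\oplus X_k$, and choose matrix units for the
$b_j$ and for the coefficient of $Z$. This yields
$\nu((1+x^*x)^{-1}x^*\,wz)=0$ for every long word $w$. Since $wz\in\cL_1$,
the lemma follows from the trace property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Let $\mathcal E:M_2(\widetilde\MM)\to\cA_E$ be the compression by $l_E+r_E$,
followed by the $\nu$-preserving conditional expectation. This
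$\cA_E$-bimodule map commutes with $\theta$, by uniqueness of the
expectation. Each $\id_{M_n}\otimes\mathcal E$ extends to a contraction of
$\cL_1+\cL_\infty$, whose norm is $\int_0^1\mu_t\,dt$. By \eqref{eq:kyfan}
and \eqref{eq:corner}, the formula $\widehat{Px}=\mathcal E(\hat x)$ defines
a completely contractive projection onto $[E]$. This proves one implication.

Conversely, let $P$ be a completely contractive projection onto $E$. Assume
first that $p\notin2\N$. Since $x-Px\in[E]\cap\ker P$ for $x\in[E]$, it
suffices to show that any $z\in[E]\cap\ker P$ is zero.

Fix $x\in E$ and put $y=z(1+x^*x)^{-1}x^*\in\cL_1+\cL_\infty$. Then
$e_{11}\otimes y\in\cL_0(l_E\cA_El_E)$, so $y\in\cL_0(\cB_E)$ by Lemma
\ref{lem:corner}. With $w_J$ as in \eqref{eq:wJ}, the operator $w_Jyw_J$ is
in $\cL_1\cap\cL_0(\cB_E)$. By Lemma \ref{lem:orth}, $\nu(b\,w_Jyw_J)=0$ for
all $b$ in a weak$^*$ dense subalgebra of $\cB_E$. Hence $w_Jyw_J=0$. The
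supports of the $w_J$ increase to the unit of $\cB_E$, so $y=0$. This means
that $z\,s(x^*x)=0$. As $x\in E$ was arbitrary, $\hat z=\hat zr_E=0$.

Suppose finally that $p\geq4$ is even, so that $1<p'<2$. Let $P^\dagger$ be
the adjoint of $P$ for the sesquilinear duality $\mathrm{tr}(y^*x)$ between
$L_p(\MM)$ and $L_{p'}(\MM)$. It is a completely contractive projection, so
its range $E'$ satisfies $E'=[E']$. Define a bijection
$j:L_p(\MM)\to L_{p'}(\MM)$ on polar decompositions by
$j(w|x|)=w|x|^{p-1}$. The elements $x$ and $j(x)$ norm each other, so
smoothness gives $E'=j(E)$. Moreover $W^*(\hat x)=W^*(\widehat{j(x)})$ for
every $x$. Thus $\cA_{E'}=\cA_E$, and $j([E])=[E']=E'=j(E)$. Hence $[E]=E$.
\end{proof}

\subsection{The image of the unit}
Let $\MM$ carry a normal faithful tracial state, let
$1\in E\subset L_p(\MM)$, and let $\NN$ be arbitrary. At the end of
\cite{dlS} it is asked whether, for an isometry $u:E\to L_p(\NN)$ with
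$u(1)\geq0$, the operator $u(1)$ commutes with $u(E)$ and has full support
in $u(E)$. For complete isometries the answer is positive.

\begin{cor}\label{cor:commute}
In this situation, assume that $p\notin2\N$ and that $u$ is a complete
isometry. Let $f$ be the support of $u(1)$. Then $u(1)u(x)=u(x)u(1)$ and
$fu(x)=u(x)f=u(x)$ for all $x\in E$.
\end{cor}

\begin{proof}
In Haagerup's picture, $1$ becomes a central positive operator $h$ with
support $1$. Apply the $*$-isomorphism of Corollary \ref{cor:state}.
\end{proof}

For mere isometries the answer is negative. Let $g_1,g_2$ be independent,
identically distributed centered circular Gaussian variables with
$\mathbb E|g_1|^p=1$. Consider $x=g_2/g_1$ under the probability
$|g_1|^p\,d\mathbb P$. For $z_1,z_2\in\C$,
\[
\|z_1+z_2x\|_p=(|z_1|^2+|z_2|^2)^{1/2}
=\|z_1e_{11}+z_2e_{12}\|_{L_p(M_2,\Tr)}.
\]
So $1\mapsto e_{11}$, $x\mapsto e_{12}$ is an isometry for which both
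conclusions fail.

\bigskip

Our arguments leave two questions undecided. Proposition \ref{prop:size}
rules out a fixed matrix size in Theorems \ref{thm:main} and
\ref{thm:tracial}, but not in the results of this section. Does Corollary
\ref{cor:commute} hold when only $u_2$ is isometric? And in Theorem
\ref{thm:proj}, is it enough that $P_2$ be contractive, as it is for
Schatten classes \cite{LRR}?

\end{document}
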